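\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\fn}{\mathfrak n}\newcommand{\fl}{\mathfrak l}
\newcommand{\Can}{\mathcal C^{\mathrm{an}}}\newcommand{\Calg}{\mathcal C^{\mathrm{alg}}}
\newcommand{\HM}{\mathrm{HM}}\newcommand{\Div}{\mathrm{Div}}
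\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\dif}{\,\mathrm d}
\title{The Morse Homology of Toda Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We compute the real Morse homology of the Toda system of any simple Lie
algebra on a closed oriented surface $M$, for all noncritical parameters and
all singular sources of nonnegative integer strength. In the block
$\prod_i(4\pi\beta_i,4\pi(\beta_i+1))$ it is
\[
 \HM_q(\beta)\cong H_{q-2|\beta|}(\fl;V)_\beta,\qquad
 \fl=\fn\otimes H^{\leq1}(M)\ \oplus\ [\fn,\fn]\otimes H^2(M),
\]
where $\fn$ is the nilradical of a Borel subalgebra and $V$ is the tensor
product of the representations attached to the sources. This gives the Betti
numbers of the low sublevels of the Toda functional. The recent degree formula
for $SU(3)$ is their Euler characteristic. The homology also detects solutions
where the degree vanishes and gives their Morse indices. For $SU(3)$ on a
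torus, where the degree is one, it forces a generic number of solutions that
grows at least quadratically.

For the proof, we localize the homology on a space of measures and show that
the sign of the Pohozaev form determines the resulting sheaf. By Kostant's
theorem, Lie algebra chains define the same sheaf.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected oriented surface of genus $g$ with a
Riemannian metric of area one, and $G$ is the mean-zero Green function of
$-\Delta$. Let $\mathfrak g$ be a split real simple Lie algebra with simple
roots $\alpha_1,\dots,\alpha_n$, positive roots $R^+$ and invariant inner
product $(\cdot,\cdot)$. Put $d_i=(\alpha_i,\alpha_i)/2$, and let $A=(a_{ij})$,
$a_{ij}=(\alpha_i,\alpha_j)/d_i$, be the Cartan matrix. Given a finite set
$S\subset M$ of marked points, integers $\gamma_{i,p}\geq0$ and smooth positive
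functions $h_i^*$, set
$h_i=h_i^*\exp(-4\pi\sum_{p\in S}\gamma_{i,p}G(\cdot,p))$. The Toda system with
parameters $\rho_i>0$ is
\begin{equation}\label{toda}
 -\Delta u_i=\sum_{j=1}^na_{ij}\rho_j
 \left(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\right),\qquad
 \int_Mu_i=0,\qquad i=1,\dots,n.
\end{equation}
It is called regular if $S=\varnothing$. Its solutions are the critical points of
\[
 J_\rho(u)=\frac12\sum_{i,j}d_i(A^{-1})_{ij}\int_M\nabla u_i\cdot\nabla u_j
 -\sum_id_i\rho_i\log\int_Mh_ie^{u_i}
\]
on the space $\cH$ of $n$-tuples of mean-zero $H^1$ functions.

We identify $\sigma\in\R^n$ with $\sum\sigma_i\alpha_i$ and write
$|\sigma|=\sum\sigma_i$ when $\sigma\geq0$. For $\beta\in\Z_{\geq0}^n$ and
$\rho$ in the block $\mathcal B_\beta=\prod_i(4\pi\beta_i,4\pi(\beta_i+1))$,
the \emph{Morse homology} is
\[
 \HM_q(\beta)=H_q(\cH,\{J_\rho<-L\};\R)=\widetilde H_{q-1}(\{J_\rho<-L\};\R),
 \qquad L\gg1.
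\]
It does not depend on $L$ or on the point of the block
(Proposition~\ref{sublevels}).

We express it through a finite-dimensional graded Lie algebra. Let
$\fn\subset\mathfrak g$ be spanned by root vectors $f_\alpha$ of weight
$-\alpha$, $\alpha\in R^+$, and let $\fn'=[\fn,\fn]$. For $p\in S$, let $V_p$
be the irreducible $\mathfrak g$-module whose highest weight $\lambda_p$
satisfies $(\lambda_p,\alpha_i)=d_i\gamma_{i,p}$. Put $V=\bigotimes_pV_p$ and
\[
 \fl=\fn\otimes\bigl(H^0(M)\oplus H^1(M)\bigr)\oplus\fn'\otimes H^2(M),\qquad
 [x\otimes a,y\otimes b]=[x,y]\otimes ab.
\]
This algebra acts on $V$ through its quotient $\fn\otimes H^0(M)=\fn$. The
Chevalley--Eilenberg complex $C_*(\fl;V)$ is the tensor product of $V$, in
degree zero, with the free graded-commutative algebra on $\fl$, where
$f_\alpha\otimes a$ has degree $1-j$ for $a\in H^j(M)$. We say that
$f_\alpha\otimes a$ has \emph{mass} $\alpha$, and that a vector of weight
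$\lambda_p-\sigma$ in $V_p$ has mass $\sigma$. The differential preserves the
total mass. A subscript $\beta$ denotes the part of mass $\beta$, which is
finite-dimensional.

\begin{theorem}\label{main}
For all $\beta\in\Z_{\geq0}^n$ and all $q$,
\begin{equation}\label{formula}
 \HM_q(\beta)\cong H_{q-2|\beta|}(\fl;V)_\beta .
\end{equation}
Let $\rho\in\mathcal B_\beta$. If $H_*(\fl;V)_\beta\ne0$, then \eqref{toda} has
a solution. If all solutions are nondegenerate, at least
$\dim H_{q-2|\beta|}(\fl;V)_\beta$ of them have Morse index $q$.
\end{theorem}

Nondegeneracy holds for generic $h_i^*$ by the usual transversality argument
\cite{DM,Bat}. The Euler characteristic of \eqref{formula} is therefore the
Leray--Schauder degree $\deg_\beta$, and counting generators gives
\begin{equation}\label{degree}
 \sum_\beta\deg_\beta x^\beta=\prod_{i=1}^n(1-x_i)^{-1}
 \prod_{\alpha\in R^+}(1-x^\alpha)^{\chi(M)}\sum_\sigma(\dim V_\sigma)\,x^\sigma .
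\end{equation}
For $n=1$ this is the formula of Chen and Lin \cite{CL03,CL15}. For the regular
$SU(3)$ system it is the main theorem of Lee, Li, Wei, Yang and Zhang
\cite{LLWYZ}, who obtained it from the degree jumps across the walls of the
blocks. In \cite{LLWYZ2} they treat $SU(3)$ with sources of all real strengths
greater than $-1$.

Much is lost in the Euler characteristic. For the regular $SU(3)$ system on a
torus the degree is always $1$. The total Betti numbers in the blocks $(1,1)$,
$(2,2)$ and $(3,3)$ are $5$, $21$ and $41$, and in the block $(m,m)$ the total
is asymptotic to $10m^2/3$ (Corollary~\ref{torus}). On the sphere, the homology
gives solutions in blocks of degree zero (Corollary~\ref{sphere}).

The topology of the low sublevels is the central question in the variational
theory of \eqref{toda}. For the regular scalar equation, Malchiodi \cite{Mal}
identified them with spaces of formal barycenters, whose homology was studied
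by Kallel and Karoui \cite{KK}. For systems, different components can
concentrate at one point at different rates. Malchiodi and Ruiz \cite{MR}
analyzed this interaction for $SU(3)$ in the block $(1,1)$, and Jevnikar, Kallel
and Malchiodi \cite{JKM} did so in the blocks $(m,1)$. In positive genus,
Battaglia, Jevnikar, Malchiodi and Ruiz \cite{BJMR} avoided the interaction by
retracting onto disjoint curves. Battaglia \cite{Bat} deduced multiplicity
bounds from this construction; for the regular system on a torus they give one
solution. These works exhibit nontrivial topology in the low sublevels. We know
of no earlier computation of all their Betti numbers in a block where two
coupled components are supercritical.

Our proof constructs no bubbling solutions. We regard the Morse homology as the
homology of a cosheaf on the space of limiting densities, which is stratified
by the masses of the atoms. Each stratum behaves in one of two ways, according
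to the sign of the Pohozaev form on a unit cube. These two rules determine the
homology. A cosheaf built from Lie algebra chains obeys the same rules, because
the Pohozaev form is also the Casimir eigenvalue in Kostant's theorem.

Several ingredients come from earlier work. Sheaves on spaces of colored
divisors whose stalks are chains of $\fn$ are used by Braverman and Gaitsgory
\cite{BG}. Gaitsgory \cite{Gai} characterizes such sheaves by extending them
across one diagonal at a time. Knudsen \cite{Kn} uses chains of Lie algebra
valued forms to compute the homology of configuration spaces. The a priori
bounds for \eqref{toda} are known in types $A_n,B_n,C_n,G_2$ \cite{LWYZ,LYZ},
and Nie \cite{Nie} determined the local masses in all types for constant
coefficients. We include a short proof of the bounds in all types, based on the
holonomy idea of \cite{JLW}.

In Section~\ref{sec2} we deduce Theorem~\ref{main} from three propositions and
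work out its consequences. The propositions are proved in
Sections~\ref{sec3}--\ref{sec5}.

\section{Setting and proof of Theorem 1.1}\label{sec2}

\subsection{Functional setting and notation}
Inequalities between vectors, and integer parts of vectors, are componentwise.
A number added to a vector is added to each component. For $x\notin S$ we put
$\gamma_{i,x}=0$, $\lambda_x=0$ and $V_x=\R$. We multiply the weights by
constants so that $\int_M\log h_i=0$. Write $\rho=4\pi\tau$ and
\[
 I_\tau(u)=\frac{J_\rho(u)}{4\pi}=\frac12\|u\|^2-\tau\cdot K(u),\qquad
 K_i(u)=d_i\log\int_Mh_ie^{u_i}.
\]
This fixes the Hilbert norm of $\cH$. Jensen's inequality gives $K\geq0$. By the
Moser--Trudinger inequality, $K$ is smooth, is bounded on bounded sets and has
compact gradient.

\begin{proposition}\label{sublevels}
Let $\tau\leq\tau'$ belong to $\beta+(0,1)^n$. The following hold for all large
$L$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
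\item If $a\geq L$, then $\{I_\tau<a\}$ is weakly contractible.
\item If $a\leq a'\leq-L$, the inclusion
$\{I_\tau<a\}\subset\{I_{\tau'}<a'\}$ is a weak homotopy equivalence.
\item If all critical points of $I_\tau$ are nondegenerate, they are finite in
number and satisfy the Morse inequalities for the pair $(\cH,\{I_\tau<-L\})$.
\end{enumerate}
\end{proposition}

Section~\ref{sec3} contains the proof. Two points of a block have a common
upper bound in the block. Hence the weak homotopy type of the low sublevels is
constant on each block.

\subsection{The Pohozaev form and the strata}\label{strata}
Let $\varpi$ be half the sum of the positive roots. The Pohozaev form at
$x\in M$ is the concave function
\begin{equation}\label{P}
 P_x(\sigma)=\sum_id_i\sigma_i\bigl(2+2\gamma_{i,x}-(A\sigma)_i\bigr)
 =\|\lambda_x+\varpi\|^2-\|\lambda_x+\varpi-\sigma\|^2 .
\end{equation}
We call $\kappa\in\Z_{\geq0}^n$ \emph{stable at $x$} if $P_x\geq0$ on the cube
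$\kappa+[0,1]^n$, or equivalently at its vertices. The vector $0$ is stable,
since $a_{ij}\leq0$ for $i\neq j$.

\begin{lemma}\label{positive}
If $\kappa$ is stable at $x$, then $P_x(\sigma)>0$ for every nonzero
$\sigma\in\kappa+[0,1)^n$.
\end{lemma}
\begin{proof}
If $P_x(\sigma)=0$, then $\sum\sigma_i\partial_iP_x(\sigma)=-(\sigma,\sigma)<0$.
Thus a small increase of some coordinate makes $P_x$ negative inside the cube.
\end{proof}

Fix $\beta$. Let $X$ be the set of $n$-tuples $\mu$ of nonnegative measures on
$M$ with $\mu(M)<\beta+1$, with the weak topology. It is convex, locally compact
and metrizable, and its convex open subsets form a basis. For $\mu\in X$ set
\[
 [\mu]=\sum_{x\in M}\tfrac14\bigl\lfloor4\mu(\{x\})\bigr\rfloor\,\delta_x .
\]
We round to quarters, rather than integers, so that the discarded part of an
atom is small enough for the Brezis--Merle estimate. The \emph{type} of $\mu$
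consists of the coefficients of $[\mu]$ at the marked points and the unordered
list of its nonzero coefficients at the other points. There are finitely many
types. We order them by increasing $|[\mu](M)|$, then by decreasing length of
the list, and break the remaining ties arbitrarily. Let $Z_0,Z_1,\dots$ be the
corresponding strata of $X$, so that $Z_0=\{[\mu]=0\}$. A stratum is
\emph{stable} if, for its elements $\mu$, the vector
$\lfloor\mu(\{x\})\rfloor$ is stable at $x$ for every $x$. Otherwise it is
\emph{unstable}.

Let $\mu^0\in Z_j$ and $[\mu^0]=\sum\kappa_x\delta_x$ with all $\kappa_x\ne0$.
Choose small disjoint closed disks $\Delta_x$ about these points, containing no
other marked points. For $\mu$ near $\mu^0$, upper semicontinuity gives
\begin{equation}\label{near}
 \mu(\Delta_x)<\kappa_x+\tfrac14,\qquad
 \mu(\Delta_x)<\mu^0(\{x\})+\tfrac18,\qquad
 \operatorname{supp}[\mu]\subset\textstyle\bigcup_x\Delta_x .
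\end{equation}
In particular $[\mu](\Delta_x)\leq\kappa_x$. It follows that
\begin{equation}\label{member}
 \mu\in Z_j\iff
 \text{each $\Delta_x$ contains a point $y$ with $\mu(\{y\})\geq\kappa_x$,
 where $y=x$ if $x\in S$,}
\end{equation}
and that in all other cases $\mu$ has an earlier type. Hence
$X_j=Z_0\cup\dots\cup Z_j$ is open.

\subsection{Admissible cosheaves}
Let $\Bbbk$ be a field. By a \emph{cosheaf} on $X$ we mean a covariant functor
$\cC$ from open sets to nonnegatively graded chain complexes over $\Bbbk$, with
$\cC(\varnothing)=0$ and the following properties.
\begin{enumerate}[label=\textup{(C\arabic*)},leftmargin=*]
\item The cone of $\cC(U\cap U')\to\cC(U)\oplus\cC(U')$ maps
quasi-isomorphically to $\cC(U\cup U')$.
\item The functor $H_*(\cC(\cdot))$ takes directed unions to direct limits.
\end{enumerate}
Write $H_*(U)$ for the homology of $\cC(U)$, and $H_*(U,U')$ for that of the
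cone of $\cC(U')\to\cC(U)$. We call $\cC$ \emph{admissible} if it also satisfies
the following conditions.
\begin{enumerate}[label=\textup{(A\arabic*)},start=0,leftmargin=*]
\item For open $U\subset Z_0$ there are compatible chain maps $\cC(U)\to\Bbbk$,
which are quasi-isomorphisms when $U$ is convex and nonempty.
\item If $Z_j$ is unstable, every neighborhood $U$ of a point of $Z_j$ contains
a neighborhood $U'$ of that point for which $H_*(U')\to H_*(U)$ is zero.
\item If $Z_j$ is stable and $j\geq1$, every neighborhood $U\subset X_j$ of a
point of $Z_j$ contains a neighborhood $U'$ of that point for which
$H_*(U',U'\setminus Z_j)\to H_*(U,U\setminus Z_j)$ is zero.
\end{enumerate}

\begin{lemma}\label{unique}
Up to isomorphism, the dual space $H_q(X)^*$ is the same for all admissible
cosheaves over $\Bbbk$.
\end{lemma}
\begin{proof}
Let $\cF$ be the complex of sheaves associated with the presheaf
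$U\mapsto\cC(U)^*$. By (C1) and induction, the \v Cech complex of a finite open
cover of $U$ computes $H_*(U)$. By (C2), so does that of any open cover. On a
paracompact space, the \v Cech cohomology of a presheaf equals the cohomology of
the associated sheaf \cite[II.5.10]{God}, and this extends to complexes that are
bounded below. Thus $\mathbb H^q(U,\cF)=H_q(U)^*$ for all open $U$.

By (A0), $\cF|_{Z_0}$ is quasi-isomorphic to the constant sheaf $\Bbbk$. Let
$\iota\colon X_{j-1}\to X_j$ be the inclusion. If $Z_j$ is unstable, the stalks
of $\cF$ on $Z_j$ are acyclic by (A1). If $Z_j$ is stable, (A2) says that the
direct limit of $\mathbb H^*(U,U\setminus Z_j;\cF)$ over the neighborhoods of
any point of $Z_j$ vanishes. Therefore
\begin{equation}\label{recursion}
 \cF|_{X_j}\simeq
 \begin{cases}\iota_!\bigl(\cF|_{X_{j-1}}\bigr)&\text{if $Z_j$ is unstable},\\
 R\iota_*\bigl(\cF|_{X_{j-1}}\bigr)&\text{if $Z_j$ is stable}.\end{cases}
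\end{equation}
This determines $\cF$ up to isomorphism in the derived category.
\end{proof}

\subsection{Proof of the homology formula}
Fix a nonprincipal ultrafilter $\mathfrak u$ on $\mathbb N$. For a real vector
space $E$, let $E^{\mathfrak u}$ be the space of sequences in $E$ modulo those
that vanish on a set in $\mathfrak u$. From now on $\Bbbk$ is the field
$\R^{\mathfrak u}$. This device lets us take the limit $L\to\infty$ on the level
of chains. The next two propositions are proved in Sections~\ref{sec4}
and~\ref{sec5}.

\begin{proposition}\label{analytic}
There is an admissible cosheaf $\Can$ over $\Bbbk$ with
$H_q(\Can(X))\cong\HM_q(\beta)^{\mathfrak u}$.
\end{proposition}

\begin{proposition}\label{algebraic}
There is an admissible cosheaf $\Calg$ over $\R$ with
$H_q(\Calg(X))\cong H_{q-2|\beta|}(\fl;V)_\beta$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{unique} to $\Can$ and $\Calg\otimes\Bbbk$. It shows that
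$\HM_q(\beta)^{\mathfrak u}$ has finite dimension over $\Bbbk$, equal to
$\dim H_{q-2|\beta|}(\fl;V)_\beta$. Since $E^{\mathfrak u}$ has finite dimension
$d$ over $\Bbbk$ exactly when $E$ has dimension $d$ over $\R$, this proves
\eqref{formula}. The remaining assertions follow from
Proposition~\ref{sublevels}(iii), which applies in particular when there is no
critical point.
\end{proof}

\begin{remark}
Section~\ref{sec4} works with any field in place of $\R$, so \eqref{recursion}
also governs the homology in positive characteristic. We do not evaluate it
there, and Theorem~\ref{main} says nothing about torsion. This matters on the
sphere. There the real homology vanishes in all but finitely many blocks,
although \cite{JKM} finds solutions in infinitely many.
\end{remark}

\subsection{Consequences}

\begin{corollary}
If $g\geq1$, then $\dim\HM_{2|\beta|}(\beta)\geq\binom{|\beta|+2g-1}{2g-1}$ for
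every $\mathfrak g$, all sources and every $\beta$. Hence \eqref{toda} is
solvable in every block, and for generic weights it has at least this many
solutions of Morse index $2|\beta|$.
\end{corollary}
\begin{proof}
Let $v\in V$ span the part of mass zero. For $a\in H^1(M)$, the chain
$\prod_i(f_{\alpha_i}\otimes a)^{\beta_i}\otimes v$ is a cycle of degree zero,
because $a^2=0$. The projections $\fl\to(\fn/\fn')\otimes H^1(M)$ and
$V\to\R v$ induce a chain map to a complex with zero differential. The images
$a^{\beta_1}\otimes\dots\otimes a^{\beta_n}$ of our cycles span a copy of
$\Sym^{|\beta|}H^1(M)$.
\end{proof}

\begin{corollary}\label{torus}
Consider the regular $SU(3)$ system on a torus in the block $(m,k)$, with
$m\geq k$. Put $s=m+k$. Let $\varepsilon=1$ if $s+1=3j$ for some integer
$j\leq k$, and $\varepsilon=0$ otherwise. The total Betti number is
\[
 \sum_{j=0}^k|2s-6j+1|+\sum_{j=1}^k|2s-6j+3|-2\varepsilon ,
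\]
and for generic weights the system has at least this many solutions.
\end{corollary}
\begin{proof}
The cochain algebra of $\fl$ has odd generators $\xi_1,\xi_2,\zeta,\zeta'$ and
three pairs $x,y,z$ of even generators. The mass is $(1,0)$ for $\xi_1$ and $x$,
$(0,1)$ for $\xi_2$ and $y$, and $(1,1)$ for the others. Up to signs, the
nonzero differentials are
\[
 d\zeta=\xi_1\xi_2,\qquad dz=\xi_1y-\xi_2x,\qquad d\zeta'=\det(x,y).
\]
As $\det(x,y)$ is not a zero divisor, we may drop $\zeta'$ and work over
$\R[x,y,z]/(\det(x,y))$. Setting $x=t_1w$ and $y=t_2w$ identifies this ring with
the span of the monomials in $\R[t,w,z]$ that have equal degrees in $t$ and $w$.
Then
\[
 d=(\xi_1t_2-\xi_2t_1)\,w\cdot\partial_z+\xi_1\xi_2\,\partial_\zeta .
\]
By the Clebsch--Gordan rule, $\R[w,z]$ is a sum of Jordan strings for
$w\cdot\partial_z$. For each $a\geq b\geq0$ there are $a-b+1$ strings of total
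degree $a+b$ along which the degree in $w$ runs from $b$ to $a$.

Omit $\zeta$ for the moment. Each string contributes the Koszul complex of
$\mathfrak m^b/\mathfrak m^{a+1}$, where $\mathfrak m=(t_1,t_2)$. Its $H^0$
consists of the forms of degree $a$ in $t$, and its $H^2$ consists of
$\xi_1\xi_2$ times the forms of degree $b$. In mass $(m,k)$, taking $j=b$ and
$j=a+1$ respectively, we find
\[
 \dim H^0=\sum_{j=0}^k(s-3j+1)_+,\qquad \dim H^2=\sum_{j=0}^k(3j-s)_+ .
\]
The Euler characteristic has generating function
$\bigl((1-x_1)(1-x_2)(1-x_1x_2)\bigr)^{-1}$, so it equals $k+1$. The total
dimension $2\dim H^0+2\dim H^2-(k+1)$ is the first sum in the statement. The
same count in mass $(m-1,k-1)$ accounts for the multiples of $\zeta$ and gives
the second sum. The two parts are linked by multiplication by $\xi_1\xi_2$. This
is nonzero in cohomology only on strings with $a=b$, so it has rank
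$\varepsilon$.
\end{proof}

We shall use Kostant's theorem \cite{Kos} in the following form. If $V(\nu)$ is
the irreducible module of highest weight $\nu$ and $W$ is the Weyl group, then
\begin{equation}\label{kostant}
 H_j(\fn;V(\nu))\ \text{ is the sum of one line of weight }\
 w(\nu+\varpi)-\varpi\ \text{ for each $w\in W$ of length $j$.}
\end{equation}

\begin{corollary}\label{sphere}
Consider the $SU(3)$ system on the sphere. Let $\lambda=\sum\lambda_p$, and let
$m_\nu$ be the multiplicity of $V(\nu)$ in $V$. Then
\[
 \sum_{\beta,q}\dim\HM_q(\beta)\,t^{q-2|\beta|}x^\beta
 =(1+t^{-1}x_1x_2)\sum_\nu m_\nu\sum_{w\in W}
 t^{\ell(w)}x^{\lambda+\varpi-w(\nu+\varpi)} .
\]
\end{corollary}
\begin{proof}
Here $\fl$ is the direct sum of $\fn$ and the central line $\fn'\otimes H^2(M)$,
which acts trivially on $V$. Apply \eqref{kostant}.
\end{proof}

For example, take two sources of strengths $(a,0)$ and $(0,a)$. Then
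$V=\bigoplus_{j=0}^aV(j\alpha_1+j\alpha_2)$. In each block $(j,j)$ with
$1\leq j\leq a$, the homology is $\R$ in degrees $4j-1$ and $4j$ and zero
otherwise. The degree vanishes, but a solution exists for all weights $h_i^*$.

\section{A priori bounds and deformation of sublevels}\label{sec3}

For a tuple $\mu$ of nonnegative measures, put
$u[\mu]_i=4\pi\sum_ja_{ij}G\mu_j$. Since $G$ is bounded below and $a_{ij}\leq0$
for $i\ne j$, we have $u[\mu]_i\leq8\pi G\mu_i+C$. Jensen's inequality, applied
as in Brezis--Merle \cite{BM}, gives
\begin{equation}\label{BM}
 \mu_i(B(x,r))\leq\tfrac13\quad\Longrightarrow\quad
 \int_{B(x,r/2)}e^{\frac54u[\mu]_i}\leq C_r ,
\end{equation}
because $|y|^{-5/3}$ is locally integrable in the plane. The constant depends on
$\mu$ only through a bound for its total mass.

\begin{lemma}\label{apriori}
The solutions of \eqref{toda} are bounded in $\cH$ when $\tau$ ranges over a
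compact subset of $\beta+(0,1)^n$ and the functions $\log h_i^*$ range over a
compact subset of $C^2(M)$.
\end{lemma}
\begin{proof}
\emph{Step 1. Convergence away from the atoms.}
Suppose that $u^k$ is a sequence of solutions with convergent data and
$\|u^k\|\to\infty$. Let
$\mu_i^k=\tau_i^kh_i^ke^{u_i^k}/\int h_i^ke^{u_i^k}$, so that $u^k=u[\mu^k]$. We
may assume $\mu^k\rightharpoonup\mu$. Let $\Sigma$ be the finite set where some
$\mu_i$ has an atom of mass at least $1/3$. The denominators are at least one,
so by \eqref{BM} the densities are bounded in
$L^{5/4}_{\rm loc}(M\setminus\Sigma)$. Green's formula and elliptic estimates
give $u^k\to u$ in $C^1_{\rm loc}(M\setminus\Sigma)$. In particular
$\Sigma\ne\varnothing$.

Fix $p\in\Sigma$, and put $\sigma=\mu(\{p\})$ and $\gamma_i=\gamma_{i,p}$. Take
an isothermal coordinate $z$ centered at $p$ such that $\overline B_1$ contains
no other point of $\Sigma\cup S$. Write $e^{w_i^k}$ for the Euclidean density of
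$\mu_i^k$. Uniformly on $B_{1/2}$,
\begin{equation}\label{grad}
 \nabla w_i^k(z)=2\gamma_i\frac z{|z|^2}
 -2\sum_ja_{ij}\int_{B_1}\frac{z-y}{|z-y|^2}\dif\mu_j^k(y)+O(1).
\end{equation}

\emph{Step 2. One component concentrates completely.}
Let $\xi=\vartheta z$, where $\vartheta$ is a standard cutoff equal to one on
$B_{r/2}$ and supported in $B_r$. Insert \eqref{grad} into
$\int\operatorname{div}(e^{w_i^k}\xi)=0$, multiply by $d_i$, sum over $i$ and
symmetrize. We get
\[
 \sum_id_i\int(\operatorname{div}\xi+2\gamma_i\vartheta)\dif\mu_i^k
 =\sum_{i,j}(\alpha_i,\alpha_j)\iint_{B_1\times B_1}
 \frac{(\xi(z)-\xi(y))\cdot(z-y)}{|z-y|^2}\dif\mu_i^k(z)\dif\mu_j^k(y)+O(r).
\]
The kernel is bounded independently of $r$. It equals one on
$B_{r/2}\times B_{r/2}$ and is $O(\sqrt r)$ outside
$B_{\sqrt r}\times B_{\sqrt r}$. Letting $k\to\infty$ and then $r\to0$ gives
$P_p(\sigma)=0$.

By \eqref{P}, some $i$ satisfies $(A\sigma)_i\geq2+2\gamma_i$. By \eqref{grad},
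the mean of $\log(h_ie^{u_i})$ over $\partial B_r$ is then at least
$3\log(1/r)$ for small $r$. Jensen's inequality shows that $h_ie^{u_i}$ is not
integrable. By Fatou's lemma, $\int h_i^ke^{u_i^k}\to\infty$, so $\mu_i$ is
supported on $\Sigma$.

\emph{Step 3. The atoms are integral.}
Consider the simple Lie algebra with Chevalley generators $e_i^\pm,H_i$ and
$[H_j,e_i^\pm]=\pm a_{ij}e_i^\pm$. Let it act on the sum of its fundamental
representations, with a Hermitian product such that $(e_i^+)^*=e_i^-$. Identify
$v\in\R^n$ with $\sum v_jH_j$. Then $\exp(2\pi\mathrm iv)=1$ if and only if
$v\in\Z^n$. Omit the index $k$, put $\Phi=A^{-1}w$, and define a unitary
connection on the punctured disk by
\[
 \mathcal A=\Bigl(\tfrac12\Phi_z+\sqrt\pi\sum_ie^{w_i/2}e_i^+\Bigr)\dif z
 -\Bigl(\tfrac12\Phi_{\bar z}+\sqrt\pi\sum_ie^{w_i/2}e_i^-\Bigr)\dif\bar z .
\]
Since $[\Phi,e_i^\pm]=\pm w_ie_i^\pm$, its curvature is
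$-\frac14(\Delta\Phi+4\pi\sum e^{w_i}H_i)\dif z\wedge\dif\bar z$. By
\eqref{toda}, this is bounded uniformly in $k$. In polar coordinates,
\[
 \mathcal A(\partial_\theta)=\tfrac{\mathrm i}2r\partial_r\Phi
 +O\Bigl(r\sum_ie^{w_i/2}\Bigr).
\]
For fixed $k$, the holonomy around $\partial B_r$ therefore tends to
$\exp(-2\pi\mathrm i\lambda_p)$ as $r\to0$. This element is central, because
$A\lambda_p=\gamma$ is integral. For a unitary connection, the holonomies around
the two boundary circles of an annulus differ, after conjugation by radial
transport, by at most the integral of the norm of the curvature. Thus the
holonomy around $\partial B_r$ is $\exp(-2\pi\mathrm i\lambda_p)+O(r^2)$,
uniformly in $k$.

Let $k\to\infty$. The connections converge locally uniformly off the origin, and
\eqref{grad} passes to the limit. If $\mu'$ is a measure without an atom at
zero, then
\[
 \frac1r\int_{B_r}\int_{B_1}\frac{\dif\mu'(y)}{|z-y|}\dif z
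 \leq C\int_{B_1}\min(1,r/|y|)\dif\mu'(y)\longrightarrow0\qquad(r\to0).
\]
Also $\mu(B_r\setminus\{0\})\to0$. Hence, along suitable radii $r\to0$, the
limiting form $\mathcal A(\partial_\theta)$ tends to
$\mathrm i(\lambda_p-\sigma)$ in $L^1(\mathrm d\theta)$. Comparing holonomies
gives $\exp(2\pi\mathrm i\sigma)=1$, so $\sigma\in\Z^n$. This holds at every
$p\in\Sigma$. By Step~2, some component of $\lim\tau^k$ is an integer, a
contradiction.
\end{proof}

The Palais--Smale condition is available only on bounded sets. As in Lucia's
deformation lemma \cite{Luc}, we compensate by using the bounds for nearby
parameters.

\begin{proof}[Proof of Proposition~\ref{sublevels}]
Let $Q\subset\beta+(0,1)^n$ be a compact neighborhood of the segment
$[\tau,\tau']$. By Lemma~\ref{apriori}, the set $\mathcal Z$ of solutions with
parameter in $Q$ is compact. Choose $L$ larger than $|I_\tau|$ and $|I_{\tau'}|$
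on $\mathcal Z$. Let $\vartheta$ be smooth and nonincreasing, equal to one on
$(-\infty,0]$ and to zero on $[1,\infty)$. Given $a\leq a'$, put
$\ell(K)=(\tau'-\tau)\cdot K+a'-a\geq0$. For $R\geq-1$ and $0\leq t\leq1$, set
\[
 \Phi_{R,t}=I_\tau-a-t\,\vartheta\bigl(\epsilon\log(1+|K|)-R\bigr)\,\ell(K),
 \qquad \Omega_{R,t}=\{\Phi_{R,t}<0\}.
\]
We have $\Phi_{R,t}=\frac12\|u\|^2-\phi(K)$ with
$\nabla\phi=\tau+t\vartheta(\tau'-\tau)+O(\epsilon)$. Fix $\epsilon>0$ so small
that $\nabla\phi$ takes values in $Q$. All critical points of $\Phi_{R,t}$ then
lie in $\mathcal Z$. On the level $\Phi_{R,t}=0$ we have $I_\tau\geq a$ and
$I_{\tau'}\leq a'$.

Let $s$ be one of the parameters $R,t$, varying in a compact interval on which
zero is a regular value. The set where $|\Phi|\leq1$ and $\partial_s\Phi\ne0$ is
bounded, because $K$ is bounded there. The Palais--Smale condition holds on
bounded sets. Hence there is $\delta>0$ such that $\|\nabla\Phi\|\geq\delta$
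wherever $|\Phi|\leq\delta$ in a neighborhood of this set. Let $\psi$ be a
cutoff supported in $(-\delta,\delta)$ and equal to one near zero. The field
\[
 -\psi(\Phi)\,\partial_s\Phi\,\frac{\nabla\Phi}{\|\nabla\Phi\|^2}
\]
is smooth and bounded, and its flow preserves the sign of $\Phi$. The flow is an
isotopy between the increasing sets $\Omega$, so their inclusions are homotopy
equivalences.

If $a'\leq-L$ or $a\geq L$, zero is always a regular value. The sets
$\Omega_{R,1}$ start from $\{I_\tau<a\}$ at $R=-1$ and exhaust
$\{I_{\tau'}<a'\}$. This proves (ii). Taking $\tau'=\tau$ and letting
$a'\to\infty$ proves (i).

For (iii), take $\tau'=\tau$, $a=-L$ and $a'=L$. Fix $R$ so large that the cutoff
is one near $\mathcal Z$. Increasing $R$ further meets no critical point on the
zero level, so $\Omega_{R,1}$ is weakly contractible by (i). Now let $t$ run from
$0$ to $1$. Near $\mathcal Z$ we have $\Phi_{R,t}=I_\tau+L-2Lt$. Thus the
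critical points met by the zero level are exactly those of $I_\tau$, and each is
met once. They are finite in number by compactness. The field above, together
with the Morse lemma near these points, attaches one $q$-cell for each critical
point of index $q$ in the usual way.
\end{proof}

\section{The analytic cosheaf}\label{sec4}

This section proves Proposition~\ref{analytic}.

\subsection{The free energy}
Let $Y\subset X$ consist of the tuples with $L^2$ densities, with the $L^2$
topology. Write $Y_\tau$ and $Y_{\leq\tau}$ for the subsets where $\mu(M)=\tau$
and $\mu(M)\leq\tau$. We use the standard dual functional (see \cite{CSW})
\[
 F(\mu)=\sum_id_i\int_M\mu_i\log\frac{\mu_i}{h_i}
 -2\pi\sum_{i,j}(\alpha_i,\alpha_j)\int_M\mu_i\,G\mu_j ,
\]
which is continuous on $Y$. The function
\[
 \Lambda(u,\mu)=\frac12\|u\|^2
 +\sum_id_i\int_M\mu_i\Bigl(\log\frac{\mu_i}{h_i}-u_i\Bigr)
\]
is convex in each variable. Its minimum in $u$ is $F(\mu)$, attained at $u[\mu]$.
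Its minimum over $\mu\in Y_\tau$ is $I_\tau(u)+c_\tau$, where
$c_\tau=\sum d_i\tau_i\log\tau_i$. This minimum is attained at
$\mu_\tau[u]_i=\tau_ih_ie^{u_i}/\int h_ie^{u_i}$.

By convexity, $I_\tau\leq I_\tau(u)$ on the segment from $u$ to
$u[\mu_\tau[u]]$. For $\mu\in Y_\tau$, likewise $F\leq F(\mu)$ on the segment
from $\mu$ to $\mu_\tau[u[\mu]]$. The two maps therefore give homotopy
equivalences
\begin{equation}\label{dual}
 Y_\tau\cap\{F<a\}\simeq\{I_\tau<a-c_\tau\}.
\end{equation}
For $\mu\in Y_{\leq\tau}$ we still have $I_\tau(u[\mu])\leq F(\mu)+C$, because
$K\geq0$. In this case $F\leq F(\mu)+C$ on the second segment.

\subsection{Definition and global homology}
For open $U\subset X$, let $\cS(U)$ be the complex of sequences $(c_k)$ of real
singular chains in $Y$ whose supports lie in a single compact subset of $U$.
Compactness refers to the weak topology. Let $\cS^-(U)$ consist of the sequences
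for which $\max_{\operatorname{supp}c_k}F\to-\infty$ along $\mathfrak u$, with
$\max\varnothing=-\infty$. Define
\[
 \Can(U)=\cS(U)/\cS^-(U).
\]
This is a complex over $\Bbbk$, and (C2) is immediate. A compact subset of
$U\cup U'$ is covered by two open sets with compact closures in $U$ and $U'$.
Barycentric subdivision with respect to this cover, and its chain homotopy, do
not enlarge supports. This proves (C1) for $\cS$ and for $\cS^-$, and hence for
$\Can$.

We shall repeatedly use the following observation. A homotopy that stays in a
compact subset of $U$, and raises $F$ by at most a fixed constant, induces a chain
homotopy with values in $\Can(U)$.

The complex $\Can(X)$ is the directed union, over $\tau\in\beta+(0,1)^n$, of the
subcomplexes formed by chains in $Y_{\leq\tau}$. Let $\mathcal E_\tau$ be the
complex of all sequences of chains in $\cH$, modulo those on which
$\max I_\tau\to-\infty$ along $\mathfrak u$. By the estimates on the two
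segments, $\mu\mapsto u[\mu]$ induces a chain homotopy equivalence from the
subcomplex with index $\tau$ to $\mathcal E_\tau$. These equivalences are
compatible with increasing $\tau$. By Proposition~\ref{sublevels}(ii), the map
\[
 H_q(\cH,\{I_\tau<a\})\longrightarrow H_q(\cH,\{I_\tau<-L\})
\]
is bijective for every $a\leq-L$. Hence taking the class of each $c_k$ identifies
$H_q(\mathcal E_\tau)$ with $\HM_q(\beta)^{\mathfrak u}$. The transition maps are
isomorphisms by the same proposition. Thus
$H_q(\Can(X))\cong\HM_q(\beta)^{\mathfrak u}$.

\subsection{Adding and removing mass}
Adding a bounded density raises $F$ by at most a constant. This follows from
$(a+b)\log(a+b)\leq a\log a+b\log b+(a+b)\log2$ and the boundedness of the added
potential. Removing mass requires a smallness condition.

\begin{lemma}\label{removal}
Let $\mu\in Y$ and let $E\subset M$ be measurable. Suppose that
$\mu(B(x,r))\leq1/3$ for all $x\in E$. Then, for $\epsilon>0$ and $0\leq t\leq1$,
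\[
 F(\mu-t\mathbf 1_E\mu)\leq F(\mu)+\epsilon+C_{\epsilon,r}|\mu(E)| .
\]
\end{lemma}
\begin{proof}
Put $\mu^s=\mu-(1-s)\mathbf 1_E\mu$ and $u^s=u[\mu^s]$. By \eqref{BM} and a
covering argument, $\int_Eh_ie^{u_i^s}\leq C_r$. For $0<\delta<1$ we have
$a\log(a/b)\geq-\delta b-a\log(1/\delta)$. Therefore
\[
 \frac{\mathrm d}{\mathrm ds}F(\mu^s)
 =\sum_id_i\int_E\mu_i\Bigl(1+\log s+\log\frac{\mu_i}{h_ie^{u_i^s}}\Bigr)
 \geq-\sum_id_i\Bigl(C_r\delta+\mu_i(E)\log\frac1{s\delta}\Bigr).
\]
Integrate over $[1-t,1]$ and take $\delta$ small.
\end{proof}

On a compact subset of $Z_0$, the lemma applies with $E=M$ and a uniform $r$. It
shows that $F$ is bounded below there. For $U\subset Z_0$, the sequences in
$\cS^-(U)$ therefore vanish on a set in $\mathfrak u$, and the augmentation
defines a map $\Can(U)\to\Bbbk$. If $U$ is convex and nonempty, the linear
contraction to a point of $Y\cap U$ shows that this map is a quasi-isomorphism.
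This proves (A0).

\subsection{Isolating an atom}\label{isolate}
Fix $\mu^0\in X$, a neighborhood $U$ of $\mu^0$, and a point $p\in M$. Put
$\sigma=\mu^0(\{p\})$ and $\gamma_i=\gamma_{i,p}$. We make the following choices
in order. First take $0<\eta<1/36$. Next take an isothermal coordinate centered
at $p$, scaled so that $\overline B_6$ is a small disk containing no other marked
point and $\mu^0(\overline B_6)<\sigma+\eta$. Then take $0<\delta<1/8$. Finally
take a neighborhood $U'$ of $\mu^0$ on which
\begin{equation}\label{core}
 \mu(\overline B_6)<\sigma+\eta,\qquad \mu(B_\delta)>\sigma-\eta .
\end{equation}
Write $\mu^{\rm out}=\mathbf 1_{M\setminus B_5}\mu$. If $\eta$, the disk and $U'$
are small enough, a fixed compact subset of $U$ contains all measures
$\mu^{\rm out}+\nu$ with $\mu\in U'$, $\operatorname{supp}\nu\subset\overline B_5$
and $\sigma-\eta\leq\nu(M)\leq\sigma+\eta$. All homotopies below stay in this set.

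For planar measures, identified with their Euclidean densities, put
\[
 F_0(\nu)=\sum_id_i\int\nu_i\log\frac{\nu_i}{|z|^{2\gamma_i}}
 +\sum_{i,j}(\alpha_i,\alpha_j)\iint\log|x-y|\dif\nu_i(x)\dif\nu_j(y).
\]
If $\nu$ is supported in $B_4$ and has bounded mass, then
\begin{equation}\label{split}
 F(\mu^{\rm out}+\nu)=F(\mu^{\rm out})+F_0(\nu)+O(1).
\end{equation}
Lemma~\ref{removal} holds for $F_0$ on such measures, with the same proof. Let
$D_t$ be push-forward under $z\mapsto c+e^t(z-c)$, where $c=0$ if $p\in S$. If
$\nu$ has mass $m$, a change of variables gives
\begin{equation}\label{scale}
 F_0(D_t\nu)=F_0(\nu)-tP_p(m).
\end{equation}
We denote by $\omega$ the uniform probability measure on $B_1$.

\subsection{Unstable strata}
Suppose that $\kappa=\lfloor\sigma\rfloor$ is not stable at $p$. We prove (A1).
Take $\eta$ so small that $m^*=\sigma+\eta$ lies in $\kappa+(0,1)^n$. The number
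$P_p(m^*)$ may be positive, so dilations alone do not suffice. We first move
within the block for an auxiliary problem on the sphere.

\emph{Step 1. The auxiliary problem.}
On the round sphere $\C\cup\{\infty\}$ of area one, take the weights
$|z|^{2\gamma_i}(1+|z|^2)^{-\gamma_i-N}$, with $N$ a large integer. They have
integer sources at $0$ and $\infty$. On the set $\widehat Y_m$ of $L^2$ densities
of mass $m$, the free energy is, up to a constant depending on $m$,
\begin{equation}\label{Fhat}
 \widehat F(\nu)=F_0(\nu)
 +\sum_id_i\bigl(N+\gamma_i+2-(Am)_i\bigr)\int\log(1+|z|^2)\dif\nu_i .
\end{equation}
Let $\Psi\colon\C\to B_4$ be a radial diffeomorphism that is the identity on
$B_1$ and satisfies $|\Psi(z)|=4-1/|z|$ for large $|z|$. Its Jacobian with respect
to spherical area is bounded below, so $\Psi_*$ is bounded on $L^2$. The logarithms
of its Euclidean Jacobian and of $|\Psi(x)|/|x|$ are $O(\log(2+|x|))$. The
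logarithm of $|\Psi(x)-\Psi(y)|/|x-y|$ is $O(\log(2+|x|)+\log(2+|y|))$. We can
therefore fix $N$ such that, for all $m\in\kappa+(0,1)^n$, the coefficients in
\eqref{Fhat} are positive and
\begin{equation}\label{compare}
 F_0(\Psi_*\nu)\leq\widehat F(\nu)+C\quad\text{on }\widehat Y_m,\qquad
 \widehat F(\nu)\leq F_0(\nu)+C\quad\text{if }\operatorname{supp}\nu\subset\overline B_1 .
\end{equation}

Choose $m\in\kappa+(0,1)^n$ with $P_p(m)<0$. By \eqref{scale} and \eqref{Fhat},
the contraction $D_{-t}$ toward the origin lowers $\widehat F$ on $\widehat Y_m$
by at least $t|P_p(m)|$. It preserves each sublevel and carries every compact set
into it. Since $\widehat Y_m$ is convex, all its sublevels are weakly
contractible. Now apply Proposition~\ref{sublevels} and \eqref{dual} on the
sphere. As $m$ and $m^*$ lie in the same block, there is $L$ such that
\begin{equation}\label{contractible}
 \widehat Y_{m^*}\cap\{\widehat F<a\}
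 \quad\text{is nonempty and weakly contractible whenever }|a|\geq L .
\end{equation}

\emph{Step 2. Contraction with a bounded increase of energy.}
Let $\phi$ be a map from a finite polyhedron to $\widehat Y_{m^*}$. Let
$\nu_*\in\widehat Y_{m^*}$ satisfy $\widehat F(\nu_*)<\min\widehat F\circ\phi$.
Triangulate so that $\widehat F\circ\phi$ oscillates by less than one on each
simplex $\Delta$. Let $a(\Delta)$ be the least number
$a\geq1+\max_\Delta\widehat F\circ\phi$ with $|a|\geq L$. It does not increase on
passing to a face. By \eqref{contractible} and induction on the skeleta, there is
a homotopy from $\phi$ to the constant $\nu_*$ that maps $\Delta\times[0,1]$ into
$\{\widehat F<a(\Delta)\}$. It raises $\widehat F$ by at most $2L+2$, whatever
$\phi$ and $\nu_*$ are.

\emph{Step 3. Conclusion.}
For $\mu\in Y\cap U'$, remove the mass in $B_5\setminus B_1$ linearly, and then add
$(m^*-\mu(B_1))\omega$ linearly. By \eqref{core} and Lemma~\ref{removal}, this
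raises $F$ by at most a constant. We arrive at $\mu^{\rm out}+\nu$, where
$\nu\in\widehat Y_{m^*}$ and $\Psi_*\nu=\nu$.

Let $(c_k)$ represent a cycle of $\Can(U')$. Regard $c_k$ as the image of a chain on
the finite polyhedron formed by its simplices, with equal faces identified. After
the preceding homotopy, apply Step~2 to the component $\nu$, and follow the result
by $\Psi_*$, leaving $\mu^{\rm out}$ fixed. By \eqref{split} and \eqref{compare},
$F$ rises by at most a constant independent of $k$. If $\widehat F(\nu_*)$ is low
enough, the final chain lies in $\{F<-k\}$. Both the final chains and the tracks of
$\partial c_k$ define elements of $\cS^-(U)$. Hence $(c_k)$ is a boundary in
$\Can(U)$, which proves (A1).

\subsection{Stable strata}
Let $\mu^0\in Z_j$, with $Z_j$ stable and $j\geq1$. Shrink $U$ so that \eqref{near}
and \eqref{member} hold on it. Choose $p\in\operatorname{supp}[\mu^0]$, let
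$\kappa\neq0$ now denote the coefficient of $[\mu^0]$ at $p$, and fix $l$ with
$\kappa_l>0$. Then $\kappa\leq\sigma<\kappa+\frac14$ and $\sigma_l<2\kappa_l$. In
Section~\ref{isolate}, take $B_6\subset\Delta_p$. By Lemma~\ref{positive}, we may
take $\eta$ so small that
\begin{equation}\label{eta}
 P_p(m)\geq c_0>0\quad\text{for }\kappa-2\eta\leq m\leq\sigma+\eta,\qquad
 \theta:=\frac{\kappa_l-\eta}{\sigma_l+\eta}>\frac12 .
\end{equation}
We shall magnify the concentrated part of $\mu\in Y\cap U'$ until it spreads out.

\emph{Step 1. Center and stopping time.}
If $p\in S$, set $c=c(\mu)=0$. Otherwise let $c(\mu)$ be the geometric median, that
is, the minimizer of $c\mapsto\int_{B_6}|z-c|\dif\mu_l$. This function is strictly
convex, so $c(\mu)$ is unique and continuous in $\mu$. In the second case, every disk
$B(y,r)\subset B_6$ satisfies
\begin{equation}\label{median}
 \mu_l(B(y,r))\geq\kappa_l-\eta\quad\Longrightarrow\quad
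 |c-y|\leq\frac{2r}{2\theta-1}.
\end{equation}
This is a known property of the median \cite{Min}. Indeed, the function
$|z-c|-|z-y|$ has nonpositive integral. It is at least $-|c-y|$ everywhere, and at
least $|c-y|-2r$ on a set carrying at least the fraction $\theta$ of the mass. By
\eqref{core}, we may take $\delta$ so small that $|c|<1/8$.

The function
\[
 b_\mu(s)=\min_i\bigl(\mu_i(B(c,e^{-s}/2))-\kappa_i\bigr),\qquad s\geq0,
\]
is jointly continuous, and nonincreasing in $s$. It exceeds $-\eta$ at $s=0$, and its
limit at infinity is at most $-1/4$. For each $\mu$, the set where
$-2\eta<b_\mu<-\eta$ is thus a nonempty interval. A partition of unity gives a
continuous function $T$ on $Y\cap U'$ with
\begin{equation}\label{stop}
 -2\eta<b_\mu(T(\mu))<-\eta .
\end{equation}

\emph{Step 2. The homotopy and its energy.}
In a first stage, remove the mass in $B_5\setminus B(c,1)$ linearly. By
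Lemma~\ref{removal}, this raises $F$ by at most a constant. Put
\[
 \nu^s=\mathbf 1_{B(c,1)}D_s\bigl(\mathbf 1_{B(c,1)}\mu\bigr),\qquad
 m_s=\nu^s(\C)=\mu(B(c,e^{-s})).
\]
In a second stage, follow the path
\[
 \mu^{\rm out}+\nu^s+(m_0-m_s)\omega,\qquad 0\leq s\leq T(\mu).
\]
Both stages are continuous in the topology of $Y$.

Let $0\leq t\leq1$ and $s+t\leq T(\mu)$. We obtain $\nu^{s+t}$ from $D_t\nu^s$ by
removing the mass in $B(c,e)\setminus B(c,1)$. By \eqref{core} and \eqref{stop},
each component of $D_t\nu^s$ has mass at most $\frac14+3\eta<\frac13$ outside
$B(c,1/2)$. Moreover, $P_p(m_s)\geq c_0$ by \eqref{eta}. We use \eqref{scale}, and
Lemma~\ref{removal} for $F_0$ with $r=1/2$ and $\epsilon=c_0$, to get
\[
 F_0(\nu^{s+t})\leq F_0(\nu^s)-c_0t+c_0+C|m_s-m_{s+t}| .
\]
Sum over steps of length one and a last shorter step. The mass terms telescope, so
$F_0(\nu^s)\leq F_0(\nu^0)+C$ for all $s\leq T(\mu)$. By \eqref{split}, the whole
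homotopy raises $F$ by at most a constant independent of $\mu$.

\emph{Step 3. The homotopy leaves the stratum.}
Let $\mu^k\in Y\cap U'$, and let $\widetilde\mu^k$ lie on the path starting at
$\mu^k$. Suppose that $\mu^k\rightharpoonup\mu$ and
$\widetilde\mu^k\rightharpoonup\widetilde\mu\in Z_j$. We claim that $\mu\in Z_j$, and
that $\widetilde\mu^k$ is not the endpoint of its path for large $k$.

We may assume that all $\widetilde\mu^k$ belong to the same stage. In the first
stage $\widetilde\mu\leq\mu$, and \eqref{member} gives $\mu\in Z_j$. In the second
stage, let $s_k$ be the times and put $c_k=c(\mu^k)$. By \eqref{member},
$\widetilde\mu(\{y\})\geq\kappa$ for some $y\in\Delta_p$, with $y=0$ if $p\in S$.
Since $\widetilde\mu(\overline B_2)\geq\sigma-\eta$, the second inequality in
\eqref{near} forces $y\in\overline B_2$. The atom therefore comes from the magnified
part of $\widetilde\mu^k$. Thus there are $r_k\to0$ such that
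\[
 \mu^k\bigl(B(y_k,e^{-s_k}r_k)\bigr)\geq\kappa-o(1),\qquad
 y_k=c_k+e^{-s_k}(y-c_k).
\]
Hence $\mu$ has an atom of mass at least $\kappa$ in $\overline B_2$, located at $0$
if $p\in S$. Outside $\overline B_5$ we have $\mu=\widetilde\mu$. It follows from
\eqref{member} that $\mu\in Z_j$. By \eqref{median}, or because $y_k=c_k=0$ when
$p\in S$, the displayed disk lies in $B(c_k,e^{-s_k}/2)$ for large $k$. Then
$b_{\mu^k}(s_k)\geq-o(1)$, and \eqref{stop} gives $s_k\ne T(\mu^k)$. This proves the
claim.

By the claim, all endpoints lie in one compact subset of $U\setminus Z_j$. Also,
paths starting in a compact subset of $U'\setminus Z_j$ stay in a compact subset of
$U\setminus Z_j$. With Step~2, this shows that the inclusion of pairs
\[
 \bigl(\Can(U'),\Can(U'\setminus Z_j)\bigr)\longrightarrow
 \bigl(\Can(U),\Can(U\setminus Z_j)\bigr)
\]
is chain homotopic to a map into $\Can(U\setminus Z_j)$. This proves (A2) and
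completes the proof of Proposition~\ref{analytic}.\qed

\section{The algebraic cosheaf}\label{sec5}

This section proves Proposition~\ref{algebraic}.

\subsection{Lie algebra chains with supports}
Let $\psi$ be the character of $\fn$ with $\psi(f_{\alpha_i})=1$ for all $i$. The
differential graded Lie algebra $\fn\otimes\Omega^*(M)$ acts on $V$ by
\begin{equation}\label{action}
 (x\otimes\omega)v=\sum_{p\in S}\omega(p)\,x_pv+\psi(x)\Bigl(\int_M\omega\Bigr)v .
\end{equation}
Here $\omega(p)$ is the value of the component of degree zero, and $x_p$ acts on the
factor $V_p$. This is an action, because the last term vanishes on brackets and on
exact forms.

The Chevalley--Eilenberg chains with $k$ factors are the coinvariants of the
symmetric group, acting with the usual signs, in
$\fn^{\otimes k}\otimes\Omega^*(M)^{\otimes k}\otimes V$. The differential has four
parts. They are the exterior derivative, the bracket combined with restriction to a
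diagonal, the action on $V_p$ combined with evaluation at $p$, and $\psi$ combined
with integration over one variable. The first three preserve the mass, and the last
lowers it by a simple root. All four extend by continuity when
$\Omega^*(M)^{\otimes k}$ is replaced by $\Omega^*(M^k)$.

Let $\cL$ be the part of mass at most $\beta$ in this completed complex. Give a chain
with $k$ factors, form degree $j$ and mass $\sigma$ the degree $2|\sigma|+k-j$. This
number is nonnegative, and all four parts of the differential lower it by one. The
filtration by $k$ is finite. Hence, by the K\"unneth formula, completion does not
change the homology. For the same reason, the homology is invariant under
quasi-isomorphisms of the algebra of forms that respect the evaluations and the
integral.

Let $\Div\subset X$ be the set of finite sums $D=\sum\kappa_x\delta_x$ with
$\kappa_x\in\Z^n_{\geq0}$. It is a finite disjoint union of products of symmetric
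powers of $M$. Consider a summand of $\cL$ given by root vectors of masses
$\alpha^1,\dots,\alpha^k$ and vectors $v_p\in V_p$ of masses $\sigma_p$. It determines
a map with finite fibers,
\[
 M^k\longrightarrow\Div,\qquad
 (x_1,\dots,x_k)\longmapsto\sum_l\alpha^l\delta_{x_l}+\sum_p\sigma_p\delta_p .
\]
For open $\cD\subset\Div$, let $\cL(\cD)$ be spanned by the chains whose forms have
compact support in the preimage of $\cD$. Call $\cD$ \emph{hereditary} if
$D'\leq D\in\cD$ implies $D'\in\cD$. In that case $\cL(\cD)$ is a subcomplex.

Filter $\cL(\cD)$ by $|\sigma|$. In the associated graded complex the last part of the
differential disappears. What remains is $\Gamma_c(\cD,\Upsilon)$, where $\Upsilon$ is
a bounded complex of sheaves on $\Div$. Its terms are direct summands of finite sums of
direct images of sheaves of smooth forms, so they are soft. By the Poincar\'e lemma, its
stalk at $D=\sum\kappa_x\delta_x$ satisfies
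\begin{equation}\label{stalk}
 \Upsilon_D\simeq\bigotimes_xC_*(\fn;V_x)_{\kappa_x}
\end{equation}
up to a shift of degrees. By \eqref{kostant} and \eqref{P}, this stalk is acyclic as
soon as $P_x(\kappa_x)\ne0$ for some $x$.

\subsection{Definition of the cosheaf}
For $D\in\Div$ let $X_D$ be the convex set $\{\mu\in X:\mu\geq D\}$. For open
$U\subset X$ put
\[
 \cD(U)=\{D\in\Div:U\cap X_D\ne\varnothing\}.
\]
This set is hereditary. It is open, since $D+\nu\in U$ implies $D'+\nu\in U$ for $D'$
near $D$. Define $\Calg(U)$ as the total complex of
\[
 \bigoplus_{m\geq0}\ \bigoplus_{U_0,\dots,U_m}\cL\bigl(\cD(U_0\cap\dots\cap U_m)\bigr),
\]
with the \v Cech differential, where the $U_i$ range over all convex open subsets of $U$.

Let $\cN_U$ be the complex of sheaves on $\Div$ given by the same formula, with each
$\cL(\cD)$ replaced by the constant sheaf on $\cD$ extended by zero. The stalk of $\cN_U$
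at $D$ is the chain complex of the nerve of a cover of $U\cap X_D$ by convex relatively
open sets. Therefore, naturally in $U$,
\begin{equation}\label{nerve}
 H_*\bigl((\cN_U)_D\bigr)=H_*(U\cap X_D;\R).
\end{equation}
For the finite filtration by $|\sigma|$, the associated graded complex of $\Calg(U)$ is
$\Gamma(\Div,\Upsilon\otimes\cN_U)$. The terms of $\Upsilon\otimes\cN_U$ are soft
\cite[\S2.5]{KS}. Since $\Div$ is compact and finite-dimensional, an acyclic complex of
soft sheaves on it has acyclic global sections, even if the complex is unbounded.
Quasi-isomorphisms between our complexes can thus be checked on the stalks
$\Upsilon_D\otimes(\cN_U)_D$.

By \eqref{nerve}, (C1) and (C2) now follow from the same properties of singular homology.
For convex $U$, the set $U\cap X_D$ is contractible if $D\in\cD(U)$ and empty otherwise.
Hence the augmentation
\begin{equation}\label{convex}
 \Calg(U)\longrightarrow\cL(\cD(U))\quad\text{is a quasi-isomorphism for convex }U .
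\end{equation}
If $U\subset Z_0$ is nonempty, then $\cD(U)=\{0\}$ and $\cL(\{0\})=\R$. This proves (A0).

\subsection{Stable strata}
Let $Z_j$ be stable, $j\geq1$, and let $U\subset X_j$ be open. We show that
$\Calg(U\setminus Z_j)\to\Calg(U)$ is a quasi-isomorphism, which implies (A2). We check
this at each $D\in\Div$.

If $D\in Z_j$, then $D$ has a nonzero coefficient $\kappa_x$, which is stable at $x$.
Lemma~\ref{positive} gives $P_x(\kappa_x)>0$. Thus $\Upsilon_D$ is acyclic by
\eqref{stalk}.

If $D\notin Z_j$, use the heat flow $D+\nu\mapsto D+e^{t\Delta}\nu$ on $X_D$. For $t>0$,
its image lies in the stratum of $D$ and so misses $Z_j$. For small $t$, the flow keeps a
given compact subset of $U$ in $U$, and a given compact subset of $U\setminus Z_j$ in
$U\setminus Z_j$. Hence $H_*(U\cap X_D,(U\setminus Z_j)\cap X_D)=0$. By \eqref{nerve},
$\cN_{U\setminus Z_j}\to\cN_U$ is a quasi-isomorphism at $D$.

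\subsection{Unstable strata}
Let $\mu^0$ lie in an unstable stratum, and let $U$ be a convex neighborhood of $\mu^0$.
Put $\kappa_x=\lfloor\mu^0(\{x\})\rfloor$ and $D^0=\sum\kappa_x\delta_x$. Choose small
disjoint open disks $B_x$ about the points of $D^0$, containing no other marked points.
Let $\cD^0$ be the hereditary open set of divisors supported in $\bigcup B_x$ with
$D(B_x)\leq\kappa_x$ for all $x$.

Each element of $\cD^0$ is dominated by a divisor close to $D^0$. Thus
$\cD^0\subset\cD(U)$ if the disks are small. On the other hand, if
$D^k\leq\mu^k\rightharpoonup\mu^0$, every limit point of $D^k$ is at most $D^0$ and so
lies in $\cD^0$. Hence $\cD(U')\subset\cD^0$ for a small convex neighborhood $U'$. By
\eqref{convex}, (A1) follows once we show that $\cL(\cD^0)$ is acyclic.

Up to completion, $\cL(\cD^0)$ is the tensor product of the complexes
$C_*(\fn\otimes\Omega_c^*(B_x);V_x)_{\leq\kappa_x}$. We may replace $\Omega_c^*(B_x)$ by
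the line spanned by a $2$-form of integral one. The factor at $x$ becomes
\[
 \bigl(\Lambda(f_{\alpha_1},\dots,f_{\alpha_n})\otimes\Lambda\fn'\otimes V_x\bigr)_{\leq\kappa_x},
\]
with contraction by $\psi$ as its only differential. It splits according to the mass
$\sigma$ in $\Lambda\fn'\otimes V_x$. The summand with index $\sigma$ contains the Koszul
complex on those $f_{\alpha_i}$ with $\sigma_i<\kappa_{x,i}$ as a tensor factor. It is
therefore acyclic unless $\sigma=\kappa_x$. So the homology of the factor at $x$ is
$(\Lambda\fn'\otimes V_x)_{\kappa_x}$.

Suppose this space is nonzero. Then every vertex $\sigma$ of $\kappa_x+[0,1]^n$ occurs as a
mass in $\Lambda\fn\otimes V_x$. The character of $V(\varpi)$ is
$e^\varpi\prod_{\alpha\in R^+}(1+e^{-\alpha})$. Hence $\lambda_x+\varpi-\sigma$ is a weight
of $V(\varpi)\otimes V_x$, and its norm is at most $\|\lambda_x+\varpi\|$. By \eqref{P},
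$\kappa_x$ is stable at $x$. Since some $\kappa_x$ is not stable, one factor is acyclic.
This proves (A1).

\subsection{Global homology}
By \eqref{convex}, $\Calg(X)\simeq\cL$. We use the formality of surfaces in the form given
by \cite{DGMS}. The constants, the coclosed $1$-forms and all $2$-forms make up a
subalgebra of $\Omega^*(M)$ with the same cohomology. The coexact $1$-forms and the exact
$2$-forms make up an acyclic ideal in it, with quotient $H^*(M)$. The inclusion and the
quotient map respect the evaluations and the integral. Therefore
\[
 \cL\simeq C_*(\fn\otimes H^*(M);V)_{\leq\beta},
\]
with the action \eqref{action}.

The algebra $\fl$ is an ideal in $\fn\otimes H^*(M)$. The quotient is abelian, with basis
$t_i=f_{\alpha_i}\otimes[\mathrm{vol}]$. The module induced from the $\fl$-module $V$ is
$V\otimes\R[t_1,\dots,t_n]$, so Shapiro's lemma gives
\[
 H_*(\fl;V)=H_*\bigl(\fn\otimes H^*(M);V\otimes\R[t_1,\dots,t_n]\bigr).
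\]
The variable $t_i$ has mass $\alpha_i$ and degree $-2$. Setting all $t_i=1$ identifies the
chains of mass $\beta$ on the right with $C_*(\fn\otimes H^*(M);V)_{\leq\beta}$, with the
action \eqref{action}. It sends degree $q-2|\beta|$ to degree $q$. Thus
$H_q(\Calg(X))\cong H_{q-2|\beta|}(\fl;V)_\beta$, which completes the proof of
Proposition~\ref{algebraic}.\qed

\end{document}
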